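\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Hom}{Hom}
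\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Bicovariant differential calculi characterize\\ the Drinfeld--Jimbo quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a simple compact quantum group has a non-zero finite dimensional bicovariant differential calculus if and only if it is monoidally equivalent to a Drinfeld--Jimbo deformation $K_q$, $0<q\le1$, of a simple compact Lie group. Nothing is assumed about $R$-matrices, fusion rules or growth. We also treat all compact quantum groups with trivial center and without finite or classical quotients. Their finite dimensional bicovariant calculi are inner, and a connected one exists exactly when the quantum group is monoidally equivalent to a product of Drinfeld--Jimbo deformations.
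\end{abstract}

\section*{Introduction}

Woronowicz~\cite{Wor} proposed bicovariant differential calculi as the quantum counterpart of differential forms on a Lie group. The existence of a finite dimensional calculus is thus a natural way to say that a quantum group is a Lie group. These calculi have been classified over the standard $q$-deformations \cite{BS,HS,Maj}, and by Thibault de Chanvalon over the free orthogonal Hopf algebras~\cite{TdC}. In all these cases there is an $R$-matrix, from which calculi can be built by Jur\v co's method~\cite{Jur}. The free orthogonal Hopf algebras are much larger than the $q$-deformations, but they are monoidally equivalent to $\mathcal O_q(SL_2)$ \cite{Bic}, and their calculi are obtained in~\cite{TdC} by transport along this equivalence.

In this paper we ask which compact quantum groups have a finite dimensional bicovariant calculus at all. Call a compact quantum group \emph{simple} if its Hopf algebra is infinite dimensional and has no Hopf subalgebra other than $\CC$ and itself. Examples are the adjoint simple compact Lie groups, their $q$-deformations, the projective free orthogonal quantum groups and the quantum permutation groups $S_N^+$, $N\ge4$. For simple quantum groups, the mechanism of~\cite{TdC} turns out to be the only source of calculi.

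\begin{thmA}
A simple compact quantum group has a non-zero finite dimensional bicovariant differential calculus if and only if it is monoidally equivalent to $K_q$, for an adjoint simple compact Lie group $K$ and some $q\in(0,1]$.
\end{thmA}

A single calculus therefore forces the fusion rules of a Lie group and the existence of an $R$-matrix. By \cite[Theorem 2.6]{TdC}, the calculi are then those of $K_q$.

Theorem A is deduced from a more general result. Call a compact quantum group \emph{purely quantum} if none of its non-trivial quotients is finite or monoidally equivalent to a compact group. A calculus is \emph{connected} if $d$ vanishes only on the constants. Its \emph{adjoint representation} is the comodule of left-invariant forms.

\begin{thmB}
Let $\GG$ be a purely quantum compact quantum group with trivial center.
\begin{enumerate}
\item[(1)] Every finite dimensional bicovariant differential calculus over $\GG$ is inner.
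\item[(2)] The quotient of $\GG$ generated by the adjoint representation of such a calculus is monoidally equivalent to a product $(K_1)_{q_1}\times\dots\times(K_m)_{q_m}$, where the $K_k$ are adjoint simple compact Lie groups and $0<q_k<1$.
\item[(3)] $\GG$ has a connected finite dimensional bicovariant differential calculus if and only if $\GG$ itself is monoidally equivalent to such a product.
\end{enumerate}
\end{thmB}

A finite center can be allowed, see Theorem~\ref{th_ss} and Remark~\ref{rem_center}. Some hypotheses are needed, since all finite quantum groups and all duals of linear groups have connected finite dimensional calculi. We do not treat non-simple quantum groups with a finite or a classical quotient.

Earlier characterizations of the Drinfeld--Jimbo quantum groups start from the fusion rules \cite{KW}, or from a pointed Hopf algebra with positive braiding \cite{Ros,AS}. Here neither is given. Part (1) rests on the semisimplicity of the category of finite dimensional Yetter--Drinfeld modules. This was known for $\mathcal O_q(SL_2)$ \cite{Tak} (see also \cite{Alq}), and for unitary fusion categories \cite{Mu2}.

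The main step of the proof is to produce a maximal torus. We let a Yetter--Drinfeld module cross larger and larger irreducible representations, and we grade it by the growth rates of the singular values of the crossing. This construction is inspired by Lyapunov filtrations and by the categorical Poisson boundary of \cite{NY}. It makes the braiding triangular, in the spirit of \cite{Ufe}. We then read off Chevalley generators from the lowest terms of the braiding, much as in \cite{Ros,AS}.

Section 1 translates the problem into the language of half-braidings and proves the semisimplicity theorem. The triangular form is constructed in Section 2, and the quantized enveloping algebra in Section 3. Section 4 contains the classification.

\subsection*{Notations and Conventions}

We refer to \cite{NT} for compact quantum groups and to \cite{EGNO} for tensor categories. A \emph{unitary tensor category} is a strict rigid $C^*$-tensor category with simple unit $\one$, direct sums and subobjects. Standard duals give it a spherical trace $\Tr$, a normalized trace $\tr$ and a dimension $d$, with $d(X)\ge1$ for $X\ne0$. \emph{Subcategories} are full and closed under tensor products, duals, direct sums and direct summands, and $\langle X\rangle$ is the one generated by $X$. An object is \emph{trivial} if it is a multiple of $\one$. We write $\Gamma(\cC)$ for the universal grading group of $\cC$. Its neutral component $\cC_\ad$ is generated by the $X\ot X^*$ with $X$ simple.

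For a compact quantum group $\GG$ with Hopf algebra $H$, we put $\cC=\Rep\GG$. Quotients of $\GG$ correspond to Hopf subalgebras of $H$, and to subcategories of $\cC$. The center $Z(\GG)$ is the dual of $\Gamma(\cC)$, and $\GG/Z(\GG)$ corresponds to $\cC_\ad$. Monoidal equivalences are linear, as in \cite{TdC}. For $K$ adjoint, $\Rep K_q\simeq\Rep K_{1/q}$ consists of the type 1 modules over the quantized enveloping algebra with weights in the root lattice.

In a ribbon category, $c$ is the braiding, $\theta$ is the twist, and
\[
M_{X,W}=c_{W,X}c_{X,W},\qquad \ell_W(X)=(1\ot\Tr_W)(M_{X,W})\in\End(X).
\]
An object $X$ is \emph{transparent} if $M_{X,W}=1$ for all $W$.

\section{Bicovariant differential calculi and half-braidings}

This section recalls how calculi are described by the Drinfeld center. Its main result is that this center is semisimple for purely quantum groups with finite center.

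\begin{definition}
By \cite[Lemma 1.7]{TdC}, a finite dimensional bicovariant differential calculus over $H$ amounts to a finite dimensional Yetter--Drinfeld module $V$ with a linear surjection $\omega:H\to V$ such that
\[
\omega(xy)=\omega(x).y+\varepsilon(x)\omega(y),\qquad
\sum\omega(x)_{(0)}\ot\omega(x)_{(1)}=\sum\omega(x_{(2)})\ot S(x_{(1)})x_{(3)}.
\]
We call $(V,\omega)$ a \emph{calculus} for short. Its adjoint representation is the comodule $V$. It is \emph{inner} if $\omega(x)=\xi.x-\varepsilon(x)\xi$ for a coinvariant $\xi\in V$.
\end{definition}

The second identity shows that $V\in\cC_\ad$. It also shows that, for $X\in\cC$, the map $\omega_X:X\to X\ot V$, $w\mapsto\sum w_{(0)}\ot\omega(w_{(1)})$, is colinear. Since $dx=\sum x_{(1)}\ot\omega(x_{(2)})$, the calculus is connected if and only if $\omega_X\ne0$ for every simple $X\not\cong\one$. Equivalently, all vectors killed by the maps $\omega_X$ are coinvariant.

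For a unitary tensor category $\cC$, let $\cZ(\cC)$ be its Drinfeld center. Its objects are the $V\in\cC$ equipped with a half-braiding $\sigma_{V,X}:V\ot X\to X\ot V$, which is \emph{not} assumed to be unitary. If it is, we call $V$ \emph{unitary}. For $\cC=\Rep\GG$, the center is the category of finite dimensional Yetter--Drinfeld modules, with $\sigma_{V,X}(v\ot w)=\sum w_{(0)}\ot v.w_{(1)}$. We use the following standard facts.

\begin{enumerate}
\item[(Z1)] $\cZ(\cC)$ is a ribbon category, with $c_{V,W}=\sigma_{V,W}$ and with the duality morphisms and traces of $\cC$. By naturality of $\sigma$, the twist $\theta_V$ acts as the identity on $\Hom_\cC(\one,V)$.
\item[(Z2)] Objects of $\cZ(\cC)$ that are trivial in $\cC$ are the same as representations of $\Gamma(\cC)$.
\item[(Z3)] Replacing $\sigma_{V,X}$ by $(\sigma_{V,X}^*)^{-1}$ gives an object $V^\sharp$. The assignment $V\mapsto V^\sharp$, $f\mapsto f^*$ is a contravariant monoidal equivalence, and $M_{V^\sharp,W^\sharp}=(M_{V,W}^*)^{-1}$.
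\item[(Z4)] If $Y\in\cZ(\cC)$ is self-dual and $M_{Y,Y}=1$, then the subcategory $\langle Y\rangle$ of $\cC$ has a symmetric braiding. Indeed, on tensor powers of $Y$ the map $\sigma_{V,W}=\sigma_{W,V}^{-1}$ is natural in both variables for all morphisms of $\cC$.
\end{enumerate}

\begin{definition}
A unitary tensor category is \emph{purely quantum} if none of its non-trivial subcategories is finite or admits a symmetric braiding.
\end{definition}

This agrees with the definition in the introduction. Indeed, suppose that $\langle X\rangle$ has a symmetric braiding. After changing the braiding by signs, we may assume that its twist is $1$. The dimensions are then integers, because $\binom{d(X')}{n}=d(\Lambda^nX')\ge0$ for all $X'$ and $n$. By Deligne's theorem \cite[7.1, 6.20]{Del}, $\langle X\rangle$ is the representation category of a reductive group, hence of a compact Lie group. Note that a purely quantum category has no invertible object other than $\one$.

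\begin{lemma}\label{lem_loop}
Let $X$ be a simple object of a semisimple ribbon category with positive dimensions. If $\ell_W(X)=d(W)$ for all $W$, then $X$ is transparent.
\end{lemma}

\begin{proof}
For $k\ge1$, the scalar $(1\ot\Tr_W)(M_{X,W}^k)$ is the value of a $W$-coloured curve winding $k$ times around the $X$-strand. This curve is the closure of some $x\in\End(W^{\ot k})$ independent of $X$. The scalar is therefore $\sum_T n_T\,\ell_T(X)$, where $T$ runs over the simple objects and $n_T$ is the trace of $x$ on $\Hom(T,W^{\ot k})$. By hypothesis it has the same value as for $X=\one$. Thus $\Tr(M_{X,W}^k)=d(X)d(W)$ for all $k$. Now $M_{X,W}=\theta_{X\ot W}(\theta_X\ot\theta_W)^{-1}$ is diagonalizable, and its eigenobjects have positive dimension. So its only eigenvalue is $1$.
\end{proof}

\begin{lemma}\label{lem_unit}
Let $\cP=\langle Y\rangle$ be a unitary tensor category, with $Y$ self-dual. For $V\in\cZ(\cP)$ define a positive map on $\End_\cP(V)$ by
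\[
\Phi_V(k)=(1\ot\tr_Y)\big(\sigma_{V,Y}^*(1\ot k)\sigma_{V,Y}\big).
\]
Then $V$ is isomorphic to a unitary object in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma_{V,X}$ and $\sigma_{V,X}^{-1}$ are bounded uniformly in $X$;
\item[(b)] $V$ is simple, and $\Phi_V$ and $\Phi_{V^\sharp}$ have spectral radius $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=\sigma_{V,Y}$. The adjoint of $\Phi_{V^\sharp}$ for the trace is $\Phi'(k)=(\tr_Y\ot1)((\sigma^{-1})^*(k\ot1)\sigma^{-1})$. We first find positive invertible fixed points $k$ of $\Phi_V$ and $k'$ of $\Phi'$. The $n$-th powers of these maps are given by the same formulas with $Y^{\ot n}$ in place of $Y$. In case (a), $\Phi_V^n(1)$ and $\Phi'^n(1)$ therefore stay between two positive constants, and we take limit points of their Ces\`aro means. In case (b), the Perron--Frobenius theorem gives non-zero positive fixed points $k$ and $k'$. Then $\sigma$ maps $\ker k\ot Y$ into, hence onto, $Y\ot\ker k$. So $\ker k$ is a proper subobject of $V$ in $\cZ(\cP)$, and it vanishes. The same argument applies to $k'$.

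Let $h=\sigma^*(1\ot k)\sigma$ and $z=h^{-1/2}-h^{1/2}(k^{-1}\ot1)$. Then
\[
(1\ot\tr_Y)(z^*z)=\Phi_{V^\sharp}(k^{-1})-k^{-1}.
\]
The right hand side pairs to zero with $k'$, so $z=0$ and $h=k\ot1$. Conjugation by $k^{1/2}$ thus makes $\sigma_{V,Y}$ unitary, and with it every $\sigma_{V,X}$.
\end{proof}

\begin{theorem}\label{th_ss}
Let $\cC$ be purely quantum, with $\Gamma(\cC)$ finite. Then $\cZ(\cC)$ is semisimple. In particular, all calculi over a purely quantum group with finite center are inner.
\end{theorem}

\begin{proof}
Call a morphism $f$ of $\cZ(\cC)$ \emph{negligible} if $\Tr(gf)=0$ for all $g$ in $\cZ(\cC)$. Negligible morphisms form a tensor ideal, which is stable under partial traces. A negligible endomorphism is nilpotent, because all its powers have trace zero and dimensions are positive. Let $\mathcal U$ be the class of objects $X$ such that $M_{X,W}-1$ is negligible for all $W$. It is closed under sums, tensor products, duals and $\sharp$.

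If $\cZ(\cC)$ is not semisimple, then $\one$ is not projective. So there is a non-split extension $0\to V\xrightarrow{\,i\,}V'\to\one\to0$ with $V$ simple. The morphism $i$ is negligible. Since $\one$ is transparent, $M_{V',W}-1=(i\ot1)w$ for some $w$. Hence $M_{V,W}-1=w(i\ot1)$, and $V\in\mathcal U$.

Put $Y=V\oplus V^*$ and $\cP=\langle Y\rangle\subset\cC$. Let $T$ be a composition factor of $Y$ in $\cZ(\cP)$, and identify $\End_\cP(T)$ with $\Hom_\cP(\one,T^\sharp\ot T^*)$. Using the half-braiding of $Y$, slide the $Y$-loop in the definition of $\Phi_T(k)$ over $k$. This shows that $\Phi_T$ is composition with $d(Y)^{-1}\ell_Y(T^\sharp\ot T^*)$. That operator is unipotent, because $T^\sharp\ot T^*$ is a subquotient of $Y^\sharp\ot Y^*\in\mathcal U$. Likewise $\Phi_{T^\sharp}$ is unipotent. By Lemma~\ref{lem_unit}(b), we may take $T$ to be unitary.

For two such factors, $M_{T,T'}$ is unitary. It is also unipotent, as $M_{Y,Y}$ is. Hence $M_{T,T'}=1$. The sum of the composition factors is self-dual and has the same underlying object as $Y$. By (Z4), $\cP$ has a symmetric braiding, so it is trivial. By (Z2), $V'$ is then a representation of the finite group $\Gamma(\cC)$, and the extension splits. This is a contradiction. The last assertion follows from \cite[Lemma 1.12]{TdC}.
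\end{proof}

\section{Triangular functors}

We now show that the braiding of any finitely generated semisimple subcategory of $\cZ(\cC)$ can be put in triangular form, with a diagonal part that is unitary up to positive scalars.

\begin{definition}
Let $\cB$ and $\cA$ be braided categories, with braidings $c$ and $b$. A \emph{triangular functor} is a linear tensor functor $\Omega:\cB\to\cA$ together with decompositions $\Omega V=\bigoplus_{a\in\Lambda}(\Omega V)_a$, indexed by a totally ordered abelian group $\Lambda$. We require that the decompositions are natural in $V$, that degrees add under tensor products, and that
\[
\Omega(c_{V,W})=b_{\Omega V,\Omega W}\,\Theta_{V,W},\qquad \Theta=1+\sum_{\gamma>0}\Theta_\gamma,
\]
where $\Theta_\gamma$ lowers the degree of the first factor by $\gamma$ and raises that of the second by $\gamma$.
\end{definition}

A composite of triangular functors is triangular for the lexicographic order on the product of the two groups.

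\begin{proposition}\label{prop_step}
Let $\cP$ be a unitary tensor category generated by the underlying object of some $Y\in\cZ(\cP)$, and let $(Z_k)$ be a sequence of simple objects of $\cP$. There exist a unitary tensor functor $\Pi:\cP\to\cP'=\langle\Pi Y\rangle$ and a triangular functor $\Omega:\cZ(\cP)\to\cZ(\cP')$ such that:
\begin{enumerate}
\item[(i)] the underlying object of $\Omega V$ is $\Pi V$;
\item[(ii)] $\Omega f=\Pi f$ whenever $f$ and $f^*$ are both morphisms of $\cZ(\cP)$;
\item[(iii)] $\Omega V$ has at least two non-zero components if $\|\sigma_{V,Z_k}\|\,\|\sigma_{V,Z_k}^{-1}\|\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a free ultrafilter on $\mathbb N$. Limits and bounds are understood along it.

\emph{Step 1: the category $\cP'$.} Let $\cN$ be the following $C^*$-category. Its objects are the sequences $N=(N_k)$ such that, for some $X\in\cP$, each $N_k$ is a summand of $Z_k\ot X$. Its morphisms are bounded sequences modulo null sequences. The length of $Z_k\ot X$ is at most $d(X)^2$, so morphism spaces are finite dimensional. We write $Z=(Z_k)\in\cN$. The category $\cN$ is stable under tensoring by $\cP$ on the right. It is also stable on the left, because $Y$ has a half-braiding.

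Let $\Pi X$ be the functor $X\ot-$ on $\cN$. A morphism $\eta:\Pi X\to\Pi X'$ is a natural transformation such that $\eta_{N\ot T}=\eta_N\ot1_T$ for all $T\in\cP$. It is determined by $\eta_Z$. So these morphism spaces are finite dimensional, and $\End(\Pi\one)=\CC$. Take composition of functors as tensor product, and add subobjects. We obtain a unitary tensor category $\cP'$ and a unitary tensor functor $\Pi$.

\emph{Step 2: the grading.} Let $\Lambda$ be the group of real sequences modulo bounded ones. It is totally ordered. Let $g=(g_k)$ be a possibly unbounded sequence of invertible morphisms with source $N\in\cN$. The operators $\log|g_k|$ have a bounded number of eigenvalues. Listed in increasing order, these define finitely many elements of $\Lambda$. Let $p^a(g)\in\End_\cN(N)$ be given by the sum of the spectral projections whose eigenvalue has class $a$. If $g'$ is another such sequence, then
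\begin{equation}\label{eq_filt}
f\text{ and }g'fg^{-1}\text{ bounded}\quad\Longrightarrow\quad p^{a'}(g')\,f\,p^a(g)=0\ \text{ for }a'>a.
\end{equation}
To see this, write $f=g'^{-1}(g'fg^{-1})g$. The norm of $p^{a'}(g')fp^a(g)$ is then $O(\exp(a_k-a'_k))$, for representatives $(a_k)$ and $(a'_k)$. In particular, $p^a(g)$ does not change if $g$ is multiplied on the left by a bounded sequence with bounded inverse.

For $V\in\cZ(\cP)$ put $p^a_{V,N}=p^a(\sigma_{V,N})$. These projections are natural in $N$, because $\sigma$ is. Since $\sigma_{V,N\ot T}=(1\ot\sigma_{V,T})(\sigma_{V,N}\ot1)$, we have $p^a_{V,N\ot T}=p^a_{V,N}\ot1$. They therefore define projections $p_V^a\in\End_{\cP'}(\Pi V)$, that is, a grading of $\Pi V$. Property (iii) is clear. The grading has three further properties.

First, if $f:V\to W$ is a morphism of $\cZ(\cP)$, then $\Pi f$ does not raise the degree, by \eqref{eq_filt}.

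Second, we have $\sigma_{V,X\ot N}=(1\ot\sigma_{V,N})(\sigma_{V,X}\ot1)$. So by \eqref{eq_filt}, neither $\Pi\sigma_{V,X}$ nor its inverse raises the degree of the factor $\Pi V$.

Third, degrees add under tensor products. Indeed, by naturality,
\[
g:=(1_N\ot\sigma_{V,W})\,\sigma_{V\ot W,N}=\sigma_{V,N\ot W}(1_V\ot\sigma_{W,N})=(\sigma_{W,N}\ot1_V)\,\sigma_{V,W\ot N}.
\]
Again by naturality, $|g|=|\sigma_{V,W\ot N}|\,(1_V\ot|\sigma_{W,N}|)$, and the two factors commute. Hence $p^{a''}_{V\ot W}=\sum_{a+a'=a''}p^a_V\ot p_W^{a'}$.

\emph{Step 3: the half-braiding.} Let $\sigma^0_{V,X}=\sum_a(1\ot p^a_V)\,\Pi\sigma_{V,X}\,(p^a_V\ot1)$ be the diagonal part of $\Pi\sigma_{V,X}$. By Step 2 it is invertible and multiplicative in $X$ and in $V$. We claim that it is natural with respect to every morphism $\eta:\Pi X\to\Pi X'$ of $\cP'$.

Represent $\eta_Z$ by a bounded sequence. Naturality of $\sigma_{V,-}$ gives, for every $k$,
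\[
(\sigma_{V,X'}\ot1)(1_V\ot\eta_Z)(\sigma_{V,X}^{-1}\ot1)=(1\ot\sigma_{V,Z}^{-1})(\eta_Z\ot1_V)(1\ot\sigma_{V,Z}).
\]
Compress both sides by $1\ot p^a_{V,Z}$. On the left, all three factors are triangular, so we obtain the $Z$-component of $\sigma^0_{V,X'}(1\ot\eta)(\sigma^0_{V,X})^{-1}(1\ot p_V^a)$. For the right side, note that
\[
v=\exp(-a_k)\,\sigma_{V,Z}\,p^a_{V,Z}\qquad\text{and}\qquad v'=\exp(a_k)\,p^a_{V,Z}\,\sigma_{V,Z}^{-1}
\]
are bounded. So they are morphisms of $\cN$, and $v'v=p^a_{V,Z}$. Since $\eta$ is natural, the right side becomes
\[
(1\ot v')\,\eta_{Z\ot V}\,(1\ot v)=(1\ot v'v)\,\eta_{V\ot Z}=(\eta\ot p_V^a)_Z .
\]
This proves the claim. Hence $\sigma^0$ extends to a half-braiding on $\cP'$. We set $\Omega V=(\Pi V,\sigma^0)$. The $p_V^a$ are endomorphisms of this object.

\emph{Step 4: the functor.} Let $\Omega f$ be the degree-preserving part of $\Pi f$. By Step 2, $\Omega$ is a tensor functor into $\cZ(\cP')$, and (ii) holds. The morphism $\Omega(c_{V,W})$ is the part of $\Pi\sigma_{V,W}$ that preserves the total degree. It does not raise the degree of $\Pi V$, and its part preserving that degree is $\sigma^0_{V,W}$. So $\Omega$ is triangular.
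\end{proof}

\begin{theorem}\label{th_tri}
Let $\cC$ be a unitary tensor category and let $\cB=\langle Y\rangle$ be a semisimple subcategory of $\cZ(\cC)$. There is a triangular functor $\Omega:\cB\to\cA=\langle\Omega Y\rangle$ with the following properties.
\begin{enumerate}
\item[(a)] $\cA$ is a unitary tensor category. On simple objects its braiding is $b_{A,A'}=\chi(A,A')\,u_{A,A'}$, where $u$ is a unitary braiding and $\chi$ is a bicharacter of $\Gamma(\cA)$ with positive values.
\item[(b)] The automorphism $\rho_V$ of $\Omega V$ that compares the pivotal structure of $\cA$ with the image of that of $\cB$ has positive spectrum.
\end{enumerate}
\end{theorem}

\begin{proof}
We may take $Y$ self-dual. Start with the restriction functor $\cB\to\cZ(\cP)$, where $\cP=\langle Y\rangle\subset\cC$, with the trivial grading. As long as some component $A$ of $\Omega Y$ has $\|\sigma_{A,Z}\|\,\|\sigma_{A,Z}^{-1}\|$ unbounded over the simple $Z$, compose with a functor given by Proposition~\ref{prop_step}. This increases the number of non-zero components of $\Omega Y$. Unitary tensor functors do not increase dimensions, so that number is at most $d(Y)$, and the process stops. We obtain a triangular functor $\Omega:\cB\to\cZ(\cP)$, with a new $\cP$, for which the above quantity is bounded for every component $A$.

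The map $\sigma_{A^*,Z}$ is obtained from $\sigma_{A,Z}^{-1}$ by duality, so $\|\sigma_{A^*,Z}^{\pm1}\|\le d(A)\|\sigma_{A,Z}^{\mp1}\|$. By Lemma~\ref{lem_unit}(a), $A\ot A^*$ is isomorphic to a unitary object, and so it is semisimple. It follows that $A$ is semisimple. Indeed, if $A'\subset A$, the normalized partial trace of a retraction of $A\ot A^*$ onto $A'\ot A^*$ is a retraction of $A$ onto $A'$.

Now let $A$ be a simple summand of $\Omega Y$. We view $A\ot A^*$ as an algebra in the $C^*$-tensor category of unitary objects of $\cZ(\cP)$. It contains the unit exactly once, and the associated pairing is non-degenerate. By the main theorem of \cite{CGGH}, every such algebra is isomorphic to a special $C^*$-Frobenius algebra $Q$.

Consider $Q$-modules in $\cP$. Maps between free $Q$-modules are closed under adjoints, and every module is a summand of a free one. Replacing $A$ by an isomorphic object, we may therefore assume that it is an orthogonal summand of a free $Q$-module. Since the half-braiding of $Q$ is unitary, $A\ot Z$ and $Z\ot A$ are then orthogonal summands of free modules too. Moreover $\sigma_{A,Z}$ is a module map between them. Hence $\sigma_{A,Z}^*\sigma_{A,Z}\in\End_Q(A\ot Z)=\End(Z)$. For simple $Z$, this means that $\sigma_{A,Z}$ is a unitary times a scalar $\chi_A(Z)>0$. Clearly $\chi_A$ is a character of $\Gamma(\cP)$.

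Objects of this form are stable under tensor products and duals. There are no non-zero morphisms between two of them with different characters, and morphisms between two with the same character are closed under adjoints. Hence $\cA=\langle\Omega Y\rangle$ is a unitary tensor category. Each $\chi_A$ is a monoidal automorphism of the identity functor of $\cP$, so it commutes with half-braidings. It thus acts on a simple $A'\in\cA$ by a scalar $\chi(A,A')$. This proves (a).

The standard solution of the conjugate equations for $V$ consists of two morphisms of $\cZ(\cC)$ whose adjoints are also morphisms of $\cZ(\cC)$. By (ii), its image under $\Omega$ is a solution of the conjugate equations in $\cP$. Such a solution differs from the standard one by an invertible morphism $T$, and then $\rho_V=(T^*T)^{\pm1}$. This proves (b).
\end{proof}

\section{Root vectors}

Throughout this section, $\cB=\langle Y\rangle$ and $\Omega$ are as in Theorem~\ref{th_tri}, with $Y$ self-dual. We show that $\Theta$ is essentially the quasi-$R$-matrix of a quantized enveloping algebra. In subscripts we write $V$ for $\Omega V$.

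The first hexagon identity reads
\begin{equation}\label{eq_hex}
\Theta_{V\ot V',W}=(1\ot b_{V',W}^{-1})(\Theta_{V,W}\ot1)(1\ot b_{V',W})\,(1\ot\Theta_{V',W}),
\end{equation}
and the second one is similar. So the degrees occurring in $\Theta$ lie in the monoid generated by the finitely many positive degrees occurring in $\Theta_{Y,Y}$. This monoid is well ordered, by Dickson's lemma.

For $N,N'\in\cA$ there is a decomposition, indexed by the simple objects $A$ of $\cA$,
\[
\End(N\ot N')\cong\bigoplus_A\Hom(N,N\ot A)\ot\Hom(A\ot N',N'),
\]
in which $f\ot e$ corresponds to $(1\ot e)(f\ot1)$. We call $A$ the \emph{type} of the corresponding summand. Let $\cA_0\subset\cA$ be the subcategory of objects that are transparent and of twist $1$ for the unitary braiding $u$.

\begin{definition}
A \emph{primitive} of type $A$ and degree $\gamma>0$ is a natural family $f_V:\Omega V\to\Omega V\ot A$ that lowers the degree by $\gamma$ and satisfies
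\[
f_{V\ot W}=(1\ot b_{W,A}^{-1})(f_V\ot1)+1\ot f_W .
\]
\end{definition}

\begin{lemma}\label{lem_comm}
Let $f$ be a non-zero primitive of type $A$, let $W\in\cB$, and put $N=\Omega W$ and $\tilde f=b_{N,A}f_W$. There is a morphism $e:A\ot N\to N$ such that
\begin{equation}\label{eq_comm}
\tilde fe-(1\ot e)(b_{A,A}\ot1)(1\ot\tilde f)=1-M_{A,N}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $V$ with $f_V\neq0$. Naturality of $f$ with respect to $c_{V,W}$ gives
\[
\big[(1\ot b_{A,W})(f_V\ot1)+1\ot f_W\big]\Theta=(\Theta\ot1)\big[(1\ot b_{W,A}^{-1})(f_V\ot1)+1\ot f_W\big].
\]
The part that lowers the degree of $\Omega V$ by $\gamma$ is
\[
(1\ot f_W)\Theta_\gamma-(\Theta_\gamma\ot1)(1\ot f_W)=\big(1\ot(b_{W,A}^{-1}-b_{A,W})\big)(f_V\ot1).
\]
Write the type $A$ part of $\Theta_\gamma$ as $\sum_j(1\ot e_j)(f_j\ot1)$, where $(f_j)$ is a basis with $f_1=f_V$. Comparing the coefficients of $f_1$ gives $f_We_1-(e_1\ot1)(1\ot f_W)=b_{W,A}^{-1}-b_{A,W}$. Composing with $b_{W,A}$ yields \eqref{eq_comm} for $e=e_1$.
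\end{proof}

\begin{lemma}\label{lem_type}
The type $A$ of a non-zero primitive $f$ belongs to $\cA_0$.
\end{lemma}

\begin{proof}
Let $\theta_A$ be the twist for $b$, and put $\kappa=\chi(A,A)=|\theta_A|$.

\emph{Step 1: $\theta_A=\kappa$.} For $g:N\to N\ot A$, define $g^\vee:N^*\to N^*\ot A$ by
\[
(1\ot g^\vee)\,\mathrm{coev}=(1\ot b^{-1}_{N^*,A})(g\ot1)\,\mathrm{coev}.
\]
In $g^{\vee\vee}$ the $A$-strand makes a full turn while passing below the $N$-strand, so $g^{\vee\vee}=\theta_A^{\pm1}g$. We have $f_\one=0$, so $f$ kills the images of the coevaluations $\one\to V\ot V^*$ and $\one\to V^*\ot V$. The first fact gives $f_{V^*}=-f_V^\vee$. The second then gives $f_V\rho_V=(\rho_V\ot1)f_V^{\vee\vee}$, for a suitable choice between $\rho_V$ and its inverse. Hence $\theta_A$ is a ratio of eigenvalues of some $\rho_V$. By Theorem~\ref{th_tri}(b) it is positive.

It remains to show that $M_{A,Z}$ is a positive scalar for every simple summand $Z$ of $N=\Omega W$. We may assume that $W$ is self-dual and that $f_W\neq0$. Put $t(Z)=\chi(A,Z)\chi(Z,A)$, so that $M_{A,Z}$ is $t(Z)$ times a unitary. Let $e$ be as in Lemma~\ref{lem_comm}. Then $e$ multiplies $t$ by $\kappa^2$, and $\tilde f$ divides it by $\kappa^2$.

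\emph{Step 2: the case $\kappa=1$.} Here $e$ and $\tilde f$ preserve each summand $N'$ of $N$ on which $t$ is constant. The trace of \eqref{eq_comm} on $A\ot N'$ gives
\[
\Tr(1-M_{A,N'})=(1-\theta_A)\Tr(e\tilde f)=0.
\]
So $t\ge1$ on $N$. Since $N$ is self-dual, $t=1$. Then $M_{A,N}$ is a unitary of normalized trace $1$, and it equals $1$.

\emph{Step 3: the case $\kappa\neq1$.} Write $N=\bigoplus_wN_w$, with $t=\kappa^w$ on $N_w$. Let $-l$ be the least $w$ that occurs. We have $N_{-w}\cong N_w^*$, and $l>0$ because $f_W\ne0$. On $A^{\ot n}\ot N_{-l}$, let $\beta_1,\dots,\beta_{n-1}$ be the braidings $b_{A,A}$ of adjacent factors, and let $\beta_n=-1\ot M_{A,N_{-l}}$. These operators satisfy the braid relations of type $B_n$. So $\beta_x$ is defined for every element $x$ of that Coxeter group.

Let $e^n:A^{\ot n}\ot N_{-l}\to N_{2n-l}$ be the iterate of $e$. Since $\tilde f$ kills $N_{-l}$, induction with \eqref{eq_comm} gives $\tilde fe^n=(1\ot e^{n-1})T_n$, where
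\[
T_n=\sum_{k=1}^n\beta_1\cdots\beta_{k-1}+\sum_{k=1}^n\beta_1\cdots\beta_{n-1}\beta_n\beta_{n-1}\cdots\beta_k .
\]
This is the sum over the minimal coset representatives of $B_{n-1}$ in $B_n$. Applying $\tilde f$ $n$ times to $e^n$ therefore gives $\Sigma_n=\sum_x\beta_x$.

We decide when $\Sigma_n$ is invertible by the method of \cite{BoS}. For a set $J$ of Coxeter generators, let $\Sigma_J$ be the sum of the $\beta_x$ over the parabolic subgroup, and let $x_J$ be its longest element. Suppose that $\Sigma_{J'}$ is invertible for all $J'\subsetneq J$. Then $\Sigma_{J'}^{-1}\Sigma_J$ is the sum over the $x$ with no left descent in $J'$, and inclusion--exclusion gives
\[
\Big(\sum_{J'\subsetneq J}(-1)^{|J'|}\Sigma_{J'}^{-1}\Big)\Sigma_J=\beta_{x_J}-(-1)^{|J|}.
\]
If $J$ is connected with $k$ elements, then $\beta_{x_J}$ is a unitary times a positive scalar. This scalar is $\kappa^{k(k+1)/2}$ if $J$ does not contain the last generator, and $\kappa^{k(k-1-l)}$ if it does. If $J$ is disconnected, $\Sigma_J$ is the product over its components. By induction, $\Sigma_n$ is invertible unless $l\in\{0,\dots,n-1\}$.

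Since $e^n=0$ for large $n$, the number $l$ is an integer, and $\Sigma_l$ is invertible. So $e^l:A^{\ot l}\ot N_{-l}\to N_l$ is injective. As $d(N_l)=d(N_{-l})$, we get $d(A)=1$.

Thus $A$ is invertible and $b_{A,A}=\theta_A=\kappa$. Each $M_{A,Z}$ is now a scalar, and $e$ and $\tilde f$ preserve its phase. Repeat the computation on the summand of $N$ with a given phase, and let $\tau$ be the value of $M_{A,-}$ on the lowest component of that summand. We find $T_n=(1+\kappa+\dots+\kappa^{n-1})(1-\kappa^{n-1}\tau)$. This must vanish for some $n$, so $\tau>0$ and the phase is trivial.
\end{proof}

\begin{proposition}\label{prop_red}
There exist
\begin{itemize}
\item a finitely generated unitary tensor category $\bar\cA$ with a unitary braiding $u$, in which $\one$ is the only transparent simple object of twist $1$,
\item an abelian group $\fX$, with a symmetric biadditive real form $(\,,)$ and a homomorphism $\deg:\fX\to\Lambda$,
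\item a tensor functor $\Omega:\cB\to\bar\cA$, with a natural and multiplicative grading by weights that generate $\fX$,
\end{itemize}
such that $\Omega(c_{V,W})=u\,R$, with $R=\chi\,\Theta\in\End(\Omega V)\ot\End(\Omega W)$. Here $\chi$ acts on weight $(\mu,\nu)$ by $\exp(\mu,\nu)$, and $\Theta=1+\sum_{\deg\gamma>0}\Theta_\gamma$ with $\Theta_\gamma$ of weight $(-\gamma,\gamma)$.
\end{proposition}

\begin{proof}
We first show that all types occurring in $\Theta$ lie in $\cA_0$. Otherwise, choose $\gamma$ minimal such that some $A\notin\cA_0$ occurs in $\Theta_\gamma$. Take the part of \eqref{eq_hex} of degree $\gamma$ and type $A$. Products of two terms of lower degree have types in $\cA_0$, so they do not contribute. Applying a linear form on $\Hom(A\ot\Omega W,\Omega W)$ to $\Theta_\gamma$ thus gives a primitive of type $A$, which is non-zero for a suitable choice. This contradicts Lemma~\ref{lem_type}.

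By \cite{Mu1}, there is a unitary braided tensor functor from $(\cA,u)$ to a unitarily braided category $\bar\cA=\cA\rtimes\cA_0$, generated by its image, under which the objects of $\cA_0$ become trivial. Suppose that a summand of the image of a simple $A$ is transparent and has twist $1$. Then $A$ has twist $1$, and $\ell_W(A)=d(W)$ for all $W$, both computed for $u$. By Lemma~\ref{lem_loop}, $A\in\cA_0$. So $\bar\cA$ has the required property.

Compose $\Omega$ with this functor, and keep the grading by $\Lambda\times\Gamma(\cA)$. Let $\fX$ be the subgroup generated by the weights. All types in $\Theta$ are now trivial, which means that $\Theta\in\End(\Omega V)\ot\End(\Omega W)$. Finally, twisting the tensor structure of $\Omega$ by the bicharacter $\chi^{-1/2}$ makes $\chi$ symmetric.
\end{proof}

We keep this new $\Omega$. For a natural endomorphism $x$ of $\Omega$, let $\Delta x$ denote the family $x_{V\ot W}$. Let $K_\alpha$ act on weight $\mu$ by $\exp(\alpha,\mu)$, and call $\alpha$ \emph{null} if $K_\alpha=1$. Since $u$ is natural, we have the usual identities $R_{V\ot V',W}=R_{13}R_{23}$ and $R\,\Delta x=\Delta^{\mathrm{op}}x\,R$. In particular, if $x$ has weight $\nu-\mu$ and $\Delta x=x\ot K_\mu^{-1}+K_\nu\ot x$, then
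\begin{equation}\label{eq_nat}
\Theta\,(x\ot K_\mu^{-1}+K_\nu\ot x)=(x\ot K_\mu+K_\nu^{-1}\ot x)\,\Theta .
\end{equation}

\begin{definition}
A \emph{simple root} is a non-null $\alpha\in\fX$ with $\deg\alpha>0$ for which there is a non-zero natural endomorphism $F$ of weight $-\alpha$ with $\Delta F=F\ot K_\alpha^{-1}+1\ot F$.
\end{definition}

Such an $F$ is non-zero on $\Omega Y$, so $\alpha$ is a difference of two weights of $\Omega Y$. Hence there are finitely many simple roots $\alpha_i$. We choose one $F_i$ for each, and put $K_i=K_{\alpha_i}$.

\begin{proposition}\label{prop_U}
There are natural endomorphisms $E_i$ of weight $\alpha_i$ such that
\[
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad [E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}).
\]
The numbers $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$ form a Cartan matrix of finite type. The $E_i,F_i,K_i$ define on every $\Omega V$ a type 1 action of $U=\bigotimes_kU_{q_k}(\mathfrak g_k)$, where the $\mathfrak g_k$ are simple Lie algebras and $1\neq q_k>0$.
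\end{proposition}

\begin{proof}
The algebra $\End(\Omega V)$ acts faithfully on the finite dimensional space $\bigoplus_Z\Hom(Z,\Omega V)$, with $Z$ simple. So we may argue as with ordinary modules.

The part of weight $(-\alpha_i,0)$ of \eqref{eq_nat} for $x=F_i$ is $[\Theta_{\alpha_i},1\ot F_i]=F_i\ot(K_i-K_i^{-1})$. Applying a linear form to the first leg gives a natural $E_i$ of weight $\alpha_i$ with $[E_i,F_i]=K_i-K_i^{-1}$. If $(\alpha_i,\alpha_i)=0$, the trace of this relation on each eigenspace of $K_i$ gives $K_i=1$, which is excluded. So we have an action of $U_q(\mathfrak{sl}_2)$ with $q=\exp((\alpha_i,\alpha_i)/2)\neq1$, in which $K_i$ has positive eigenvalues. Therefore $\langle\mu,i\rangle=2(\mu,\alpha_i)/(\alpha_i,\alpha_i)$ is an integer for all $\mu\in\fX$. The set of weights of $\Omega V$ is also stable under $\mu\mapsto\mu-\langle\mu,i\rangle\alpha_i$.

We will use the following fact about an endomorphism $x$ of $\Omega V$ of weight $\beta$.
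\begin{itemize}
\item[$(*)$] If $[x,F_i]=0$ and $\langle\beta,i\rangle>0$, or if $[x,E_i]=0$ and $\langle\beta,i\rangle<0$, then $x=0$. If $\langle\beta,i\rangle=0$ and $x$ commutes with one of $E_i,F_i$, then it commutes with both.
\end{itemize}
In the first case, $x$ sends a highest vector of weight $l$ to a vector of weight greater than $l$ that is killed by $F_i^{l+1}$, hence to $0$. The second case is symmetric. The last assertion follows by applying the first two to $[E_i,x]$ or $[F_i,x]$.

The operator $\Delta E_i-(E_i\ot1+K_i\ot E_i)$ commutes with $\Delta F_i$, so it vanishes by $(*)$. For $i\ne j$, the operator $x=[E_i,F_j]$ has weight $\beta=\alpha_i-\alpha_j\neq0$ and satisfies $\Delta x=x\ot K_j^{-1}+K_i\ot x$. If $\deg\beta\ge0$, the part of weight $(\beta,0)$ of \eqref{eq_nat} is $x\ot(K_j-K_j^{-1})=0$. If $\deg\beta\le0$, the part of weight $(0,\beta)$ is $(K_i-K_i^{-1})\ot x=0$. In both cases $x=0$.

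By $(*)$ applied to $E_j$, we have $a_{ij}\le0$ for $i\ne j$. So $(a_{ij})$ is a generalized Cartan matrix, and the $(\alpha_i,\alpha_i)$ have constant sign on each of its components. The Serre element in $E_i,E_j$ commutes with $F_i$, by the usual computation, so it vanishes by $(*)$. The same holds for the Serre element in $F_i,F_j$.

If the matrix were not of finite type, it would have infinitely many positive real roots. By Dickson's lemma, and since $\deg\alpha_i>0$, these would have infinitely many different degrees. But they all lie in the finite, reflection invariant set of differences of weights of $\Omega Y$.
\end{proof}

Let $\cD$ be the category of $\fX$-graded objects of $\bar\cA$ with a compatible action of $U$. It is semisimple. Its simple objects are the $L(\lambda)\ot Z$, where $L(\lambda)$ is the simple $U$-module of dominant highest weight $\lambda\in\fX$ and $Z\in\bar\cA$ is simple. The quasi-$R$-matrix of $U$ \cite[Chapter 7]{Jan} provides $R'=\chi\Theta'$, with $\Theta'\in 1+U^-_{<0}\,\widehat\ot\,U^+_{>0}$. It satisfies the hexagon identities, and $R'\Delta x=\Delta^{\mathrm{op}}x\,R'$ for $x\in U$. We give $\cD$ the braiding $uR'$.

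\begin{theorem}\label{th_emb}
Suppose that $\one$ is the only transparent simple object of $\cB$. Then $\Omega:\cB\to\cD$ is a fully faithful braided tensor functor.
\end{theorem}

\begin{proof}
Put $\Psi=R'^{-1}R=1+\sum_{\deg\gamma>0}\Psi_\gamma$. It commutes with $\Delta(U)$, and the degrees occurring in it are well ordered. Taking homogeneous parts of $[\Psi,\Delta F_i]=[\Psi,\Delta E_i]=0$ gives
\begin{equation}\label{eq_psi}
[\Psi_\beta,1\ot F_i]=-[\Psi_{\beta-\alpha_i},F_i\ot K_i^{-1}],\qquad
[\Psi_\beta,E_i\ot1]=-[\Psi_{\beta-\alpha_i},K_i\ot E_i].
\end{equation}
If $\beta$ is null and all $\Psi_{\beta-\alpha_i}$ vanish, then both legs of $\Psi_\beta$ commute with $U$, by \eqref{eq_psi} and $(*)$.

\emph{Step 1: only null weights occur in $\Psi$.} Otherwise choose a non-null $\gamma$ of least degree with $\Psi_\gamma\ne0$. By the previous remark, the legs of all terms of lower degree commute with $U$. So by \eqref{eq_psi}, the second legs of $\Psi_\gamma$ commute with all the $F_i$. The hexagon identities for $R$ and $R'$ give
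\[
\Psi_{V\ot V',W}=R_{23}'^{-1}\,\Psi_{13}\,R'_{23}\,\Psi_{23}.
\]
The terms of $\Psi_{13}$ of lower degree commute with $R'_{23}$ and have null weight. Hence the part with third leg of weight $\gamma$ is $\chi_{23}^{-1}(\Psi_\gamma)_{13}\chi_{23}+(\Psi_\gamma)_{23}$. This says that every first leg $F$ of $\Psi_\gamma$ satisfies $\Delta F=F\ot K_\gamma^{-1}+1\ot F$. So $\gamma$ is a simple root $\alpha_i$. The second legs then have weight $\alpha_i$ and commute with $F_i$, so they vanish by $(*)$. This is a contradiction. It follows also that all legs of $\Psi$ commute with $U$.

\emph{Step 2: invariant vectors.} Let $W\in\cB$ be simple. Let $N\subset\Hom(\one,\Omega W)$ be the span of the $U$-invariant vectors of null weight, and suppose that $N\ne0$. The legs of $\Psi$ preserve $N$. Take a non-zero weight vector $v\in N$ of least degree, and let $X\in\cB$. Then $R$ and $u^2$ act trivially on $v\ot\Omega X$. The operator $R_{21}$ acts trivially up to terms whose first factor has higher degree. Since $\Omega(M_{W,X})=u^2R_{21}R$, the scalar $\ell_X(W)$ equals $d(X)$. By Lemma~\ref{lem_loop}, $W$ is transparent, so $W\cong\one$.

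\emph{Step 3: conclusion.} By Step 2 and duality, every morphism $\Omega V\to\Omega W$ of null weight that commutes with $U$ lies in $\Omega\Hom(V,W)$. So $\Omega$ is full, and it is faithful because $\cB$ is semisimple. Such a morphism must also have weight zero. Applied to the legs of $\Psi$, this gives $\Psi=1$, so $\Omega$ is braided.
\end{proof}

\section{Classification}

It remains to eliminate the unitary part $\bar\cA$, and to return from the center to the quantum group. The first lemma is an analogue of Jordan's theorem on finite linear groups.

\begin{lemma}\label{lem_fin}
Let $\bar\cA=\langle Y\rangle$ be a unitary tensor category with a unitary braiding, in which $\one$ is the only transparent simple object of twist $1$. Then $\bar\cA$ has finitely many simple objects up to tensoring with invertible objects.
\end{lemma}

\begin{proof}
Take $Y$ self-dual and containing $\one$, with simple summands $Y_i$. If $X$ is simple, a transparent simple summand $J$ of $X^*\ot X$ has twist $1$, because $X\subset X\ot J$. It is therefore trivial. So there is $\delta>0$ such that $\|M_{J,Y}-1\|\ge\delta$ for each of the finitely many non-trivial simple $J\subset Y_i^*\ot Y_i$.

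Let $Z$ be simple with $\|M_{Z,Y}-1\|<\delta/2$. Then $\|M_{Z\ot Z^*,Y}-1\|<\delta$, so $\one$ is the only common simple summand of $Z\ot Z^*$ and $Y_i^*\ot Y_i$. Hence $Y_i\ot Z$ is simple, and $M_{Z,Y_i}$ is a scalar for each $i$. It follows that $Z\ot Z^*$ is transparent, so $Z$ is invertible.

Put $s(Z,X)=\tr M_{Z,X}$. This function is multiplicative in each variable when the other one is simple, and $s(Z^*,X)=s(Z,X^*)=\overline{s(Z,X)}$. Let $Z$ be simple and not invertible. Non-zero projections in $\End(Z\ot Y)$ have normalized trace at least $d(Y)^{-2}$. So the real number $s(Z,Y)$ satisfies
\[
1-s(Z,Y)=\tfrac12\tr|M_{Z,Y}-1|^2\ge\frac{\delta^2}{8\,d(Y)^2}.
\]
Also $s(Z,Y)\ge-1+2/d(Y)$, since $\one\subset Y$. Hence $|s(Z,Y)|\le1-\epsilon$, for some $\epsilon>0$ independent of $Z$.

Let $W_1,\dots,W_m$ be simple objects such that $W_i\ot W_j^*$ has no invertible summand for $i\ne j$. For simple $X$ put $\pi_n(X)=d(X)\,d(Y)^{-n}\dim\Hom(X,Y^{\ot n})$. Then
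\[
\sum_X\pi_n(X)\,s(W_i,X)\,\overline{s(W_j,X)}=s(W_i\ot W_j^*,Y^{\ot n})
\]
is a convex combination of the numbers $s(Z,Y)^n$ with $Z\subset W_i\ot W_j^*$. Therefore
\[
\pi_n(\one)\le\sum_X\pi_n(X)\Big|\frac1m\sum_is(W_i,X)\Big|^2\le\frac1m+(1-\epsilon)^n.
\]
If $m$ could be arbitrarily large, we would get $\pi_n(\one)\le(1-\epsilon)^n$. But a category with a unitary braiding is amenable \cite[Theorem 5.31]{LR}. This means that $d(Y)$ is the norm of the fusion matrix of $Y$, or equivalently that $\pi_{2n}(\one)^{1/2n}\to1$.
\end{proof}

\begin{theorem}\label{th_cat}
Let $\cC$ be a purely quantum unitary tensor category with $\Gamma(\cC)$ trivial. Let $V\in\cZ(\cC)$ and $\cB=\langle V\rangle$. Then the underlying objects of $\cB_\ad$ generate a subcategory of $\cC$ that is monoidally equivalent to $\Rep\big((K_1)_{q_1}\times\dots\times(K_m)_{q_m}\big)$, with $K_k$ adjoint simple and $0<q_k<1$.
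\end{theorem}

\begin{proof}
By Theorem~\ref{th_ss}, $\cB$ is semisimple. By (Z2), an object of $\cB$ that is trivial in $\cC$ is trivial. Since $\cC$ is purely quantum, $\cB$ has no non-trivial invertible object and no non-trivial finite subcategory. By (Z4), it has no non-trivial transparent object. Theorem~\ref{th_emb} thus identifies $\cB$ with a subcategory of $\cD$.

The objects of $\cB$ concentrated in weight zero form a subcategory $\cB_0$ of $\bar\cA$. If two simple objects $W,W'$ of $\cB_0$ differ by an invertible object, that object is a summand of $W'\ot W^*$, so it is trivial. By Lemma~\ref{lem_fin}, $\cB_0$ is finite, hence trivial. Now let $W=L(\lambda)\ot Z$ be a simple object of $\cB$. Then $Z\ot Z^*$ is a summand of $W\ot W^*$, so it lies in $\cB_0$. Therefore $W\ot W^*=L(\lambda)\ot L(\lambda)^*$.

Each $F_i$ acts non-trivially on some $W$. So $\cB_\ad$ consists of all $U$-modules with weights in the root lattice. In other words,
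\[
\cB_\ad=\boxtimes_k\Rep(K_k)_{q_k}=\cK^+\boxtimes\cK^-
\]
as a braided category, where $\cK^+$ collects the factors with $q_k>1$ and $\cK^-$ those with $q_k<1$. Here we used that subcategories of such a product are products of some of its factors, as for the classical group, which has the same fusion rules.

The category $\cB_\ad$ has trivial grading group, so its twist is the standard one. On a non-trivial simple object of $\cK^+$ the twist is greater than $1$, and on one of $\cK^-$ it is less than $1$. By (Z1), these objects have no invariant vector in $\cC$. Hence the forgetful functor is fully faithful on $\cK^+$ and on $\cK^-$ (compare \cite{PR}).

The intersection of the two images is the image of a product of factors of $\cK^-$. Let $\cK'$ be the product of the remaining factors of $\cK^-$. For simple $W\in\cK^+$ and $W'\in\cK'$, we have $\Hom_\cC(\one,W\ot W')=\Hom_\cC(W^*,W')$, and this vanishes unless both objects are trivial. So the forgetful functor is fully faithful on $\cK^+\boxtimes\cK'$. Its image contains the images of $\cK^+$ and $\cK^-$. Replacing $q_k$ by $1/q_k$ where necessary ends the proof.
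\end{proof}

\begin{example}\label{ex_conv}
Suppose that $\Rep\GG\simeq\boxtimes_k\Rep(K_k)_{q_k}$, with $K_k$ adjoint simple and $q_k\neq1$. We recall the construction of \cite{Jur}. Choose a non-trivial simple object $X_k$ in each factor. Give $X_k$ the half-braiding $c_{X_k,-}$, and give $X_k^*$ the half-braiding $c_{-,X_k^*}^{-1}$. The sum $\xi$ of the coevaluations is a coinvariant vector of $\bigoplus_kX_k\ot X_k^*$, and it generates an inner calculus. We have $\omega_X=0$ exactly when $M_{X_k,X}=1$ for all $k$. The eigenvalue of $M_{X_k,X}$ on the product of highest weight vectors shows that a simple $X$ with this property is trivial. So the calculus is connected.
\end{example}

\begin{proof}[Proof of Theorem B]
Part (1) is contained in Theorem~\ref{th_ss}.

For (2), let $(V,\omega)$ be a calculus, given by a coinvariant vector $\xi$. Since $\omega$ is onto, $\xi$ has a non-zero component in each simple summand $W$ of $V$. So $W^*$ contains $\one$ in $\cC$, and $W\subset W\ot W^*$ in $\cC$. Hence the subcategory $\cP\subset\cC$ generated by the comodule $V$ is also generated by the underlying objects of $\cB_\ad$, where $\cB=\langle V\rangle\subset\cZ(\cC)$. Theorem~\ref{th_cat} now applies.

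One direction of (3) is Example~\ref{ex_conv}. For the other, suppose that $(V,\omega)$ is connected. By (2), it suffices to show that $\cP=\cC$. Let $X\in\cC$ be simple. Let $\mathfrak A$ be the span of the operators
\[
T_{\varphi,v}:w\mapsto(1\ot\varphi)\,\sigma_{W,X}(v\ot w)
\]
on the Hilbert space $X$. Here $W$ runs over the objects of $\cZ(\cC)$ whose underlying comodule is in $\cP$, the vector $v\in W$ is coinvariant, and $\varphi$ is a linear form on $W$. Taking tensor products shows that $\mathfrak A$ is a unital algebra. It is closed under adjoints, since $T_{\varphi,v}^*$ is an operator of the same kind for the dual of $W^\sharp$.

Let $t$ be an operator commuting with $\mathfrak A$, and put $\hat t=(t\ot1)\,\mathrm{coev}\in X\ot X^*$. Then
\[
\sigma_{V,X\ot X^*}(\xi\ot\hat t)=(t\ot1\ot1)\,\sigma_{V,X\ot X^*}(\xi\ot\mathrm{coev})=\hat t\ot\xi .
\]
This says that $\omega_{X\ot X^*}(\hat t)=0$. By connectedness $\hat t$ is coinvariant, so $t$ is a scalar. By the bicommutant theorem, $\mathfrak A$ contains all operators on $X$.

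For fixed $W$ and $v$, the $T_{\varphi,v}$ form the image of a comodule map $W^*\to X^*\ot X$. Hence $X^*\ot X\in\cP$. It follows that $\cC=\cC_\ad\subset\cP$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\GG$ be simple. Suppose first that $\cC$ has a symmetric braiding. Then $\cC\simeq\Rep K$, for an infinite compact Lie group $K$ without non-trivial proper closed normal subgroups. Such a $K$ is adjoint simple, and this is the case $q=1$.

Otherwise $\cC$ is purely quantum. It has no non-trivial invertible object, so $\cC_\ad$ is non-trivial. Thus $\cC_\ad=\cC$, and the center is trivial. Let $(V,\omega)$ be a non-zero calculus. If the comodule $V$ were trivial, then $V$ would be a trivial Yetter--Drinfeld module by (Z2), and the inner map $\omega$ would vanish. So $V$ generates $\cC$, and Theorem B(2) applies. There is only one factor, because $\GG$ is simple.

Conversely, for $q<1$ a non-zero calculus is given by Example~\ref{ex_conv}. For $q=1$, we transport the de Rham calculus of $K$ by \cite[Theorem 2.6]{TdC}.
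\end{proof}

\begin{remark}\label{rem_center}
Let $\GG$ have finite center, and suppose that $\GG/Z(\GG)$ satisfies the hypotheses of Theorem B. Then $\GG$ has a connected calculus if and only if $\GG/Z(\GG)$ is monoidally equivalent to a product of Drinfeld--Jimbo deformations as in that theorem.

Indeed, a connected calculus over $H$ restricts to a connected calculus over the Hopf algebra $H_\ad$ of $\GG/Z(\GG)$. Conversely, let $(V,\xi)$ define a connected inner calculus over $H_\ad$. The algebra $H$ is strongly graded by the finite group $\Gamma(\cC)$, with neutral component $H_\ad$. So the induced Yetter--Drinfeld module $V\ot_{H_\ad}H$ is finite dimensional and graded. The vector $\xi\ot1$ generates a calculus with $\omega_X\neq0$ for all non-trivial simple $X$. For $X\in\cC_\ad$ this holds by hypothesis, and for the other $X$ it follows from the grading.
\end{remark}

\begin{thebibliography}{CGGH}

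\bibitem[Alq]{Alq} M.~Alqady, \emph{The Drinfeld center of the generic Temperley--Lieb category}, arXiv:2603.28970.

\bibitem[AS]{AS} N.~Andruskiewitsch and H.-J.~Schneider, \emph{A characterization of quantum groups}, J. Reine Angew. Math. 577 (2004).

\bibitem[BS]{BS} P.~Baumann and F.~Schmitt, \emph{Classification of bicovariant differential calculi on quantum groups (a representation-theoretic approach)}, Comm. Math. Phys. 194 (1998).

\bibitem[Bic]{Bic} J.~Bichon, \emph{The representation category of the quantum group of a non-degenerate bilinear form}, Comm. Algebra 31 (2003).

\bibitem[BoS]{BoS} M.~Bo\.zejko and R.~Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. 300 (1994).

\bibitem[CGGH]{CGGH} S.~Carpi, T.~Gaudio, L.~Giorgetti and R.~Hillier, \emph{Haploid algebras in $C^*$-tensor categories and the Schellekens list}, Comm. Math. Phys. 402 (2023), arXiv:2211.12790.

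\bibitem[Del]{Del} P.~Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[HS]{HS} I.~Heckenberger and K.~Schm\"udgen, \emph{Classification of bicovariant differential calculi on the quantum groups $SL_q(n+1)$ and $Sp_q(2n)$}, J. Reine Angew. Math. 502 (1998).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.

\bibitem[Jur]{Jur} B.~Jur\v co, \emph{Differential calculus on quantized simple Lie groups}, Lett. Math. Phys. 22 (1991).

\bibitem[KW]{KW} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. 16 (1993).

\bibitem[LR]{LR} R.~Longo and J.~E.~Roberts, \emph{A theory of dimension}, $K$-Theory 11 (1997).

\bibitem[Maj]{Maj} S.~Majid, \emph{Classification of bicovariant differential calculi}, J. Geom. Phys. 25 (1998).

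\bibitem[M\"u1]{Mu1} M.~M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. 150 (2000).

\bibitem[M\"u2]{Mu2} M.~M\"uger, \emph{From subfactors to categories and topology II}, J. Pure Appl. Algebra 180 (2003).

\bibitem[NT]{NT} S.~Neshveyev and L.~Tuset, \emph{Compact quantum groups and their representation categories}, Soc. Math. France, 2013.

\bibitem[NY]{NY} S.~Neshveyev and M.~Yamashita, \emph{Poisson boundaries of monoidal categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[PR]{PR} C.~Pinzari and J.~E.~Roberts, \emph{A rigidity result for extensions of braided tensor $C^*$-categories derived from compact matrix quantum groups}, arXiv:1007.4480.

\bibitem[Ros]{Ros} M.~Rosso, \emph{Quantum groups and quantum shuffles}, Invent. Math. 133 (1998).

\bibitem[Tak]{Tak} M.~Takeuchi, \emph{Finite-dimensional representations of the quantum Lorentz group}, Comm. Math. Phys. 144 (1992).

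\bibitem[TdC]{TdC} M.~Thibault de Chanvalon, \emph{Classification of bicovariant differential calculi over free orthogonal Hopf algebras}, arXiv:1408.6215.

\bibitem[Ufe]{Ufe} S.~Ufer, \emph{Triangular braidings and pointed Hopf algebras}, arXiv:math/0407436.

\bibitem[Wor]{Wor} S.~L.~Woronowicz, \emph{Differential calculus on compact matrix pseudogroups (quantum groups)}, Comm. Math. Phys. 122 (1989).

\end{thebibliography}

\end{document}
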